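\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{problem}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{convention}[theorem]{Convention}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Alg}{\mathcal{C}}
\newcommand{\Ord}{\mathcal{O}}

\title[The a-T-menable Bieri--Strebel groups]{The a-T-menable Bieri--Strebel groups: a square-root threshold for Pisot slopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G(I;A,P)$ be the group of piecewise linear homeomorphisms of an interval $I$ with slopes in a group $P$ and breakpoints in a $\Z[P]$-module $A$. We prove that $G(I;A,P)$ is a-T-menable if and only if $P$ is generated by an algebraic integer $\lambda>1$ whose other conjugates have modulus at most $\lambda^{-1/2}$, and $A$ spans a one-dimensional vector space over $\Q(\lambda)$. In all other cases the group has an infinite subset with relative property (T).

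Thus the golden ratio and tribonacci groups are a-T-menable, while the group with the Pisot slope $2+\sqrt2$ is not. The same criterion holds for stabilizers of finite sets and for Stein's analogues of $T$ and $V$.
\end{abstract}

\maketitle

\section{Introduction}

The memoir \cite{BS} of Bieri and Strebel attaches a group $G(I;A,P)$ to a closed interval $I\subseteq\R$ of positive length, a subgroup $P\neq\{1\}$ of $\R_{>0}$, and a $\Z[P]$-submodule $A\neq0$ of $\R$. Its members are the increasing piecewise linear homeomorphisms of $I$ that preserve $A\cap I$, have slopes in $P$, and have finitely many breakpoints, all in $A$. Stein \cite{Stein} studied the corresponding groups of circle homeomorphisms and of right-continuous piecewise affine bijections of $[0,\ell)$, for $0<\ell\in A$. We denote these by $T(\ell;A,P)$ and $V(\ell;A,P)$. Thompson's groups arise from the pair $(\Z[1/2],\langle2\rangle)$.

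Farley proved that diagram groups and Thompson's groups act properly on CAT(0) cubical complexes, and hence are a-T-menable \cite{Fa1,Fa2}. In \cite{Fa3} he shows that the stabilizers of finite sets in $G([a,b];\Z[1/n],\langle n\rangle)$ are diagram groups, so that the same conclusion holds for them. (He credits the observation that they are diagram groups to Golan-Polak and Sapir.) These arguments rest on the tree of standard $n$-adic intervals, which a general pair $(A,P)$ lacks. For example, Stein's group $F_{2,3}$ does not embed in $V$ \cite{HSZ}. On the other hand, no group of piecewise affine transformations of an interval or circle contains an infinite Kazhdan group \cite{Co2,LMT}, in contrast with the Brin--Thompson groups of large dimension \cite{FSS}.

We determine exactly which of the groups of Bieri, Strebel and Stein are a-T-menable. The answer depends on the following condition.

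\begin{definition}\label{def:tame} (Tame pairs)
The pair $(A,P)$ is \emph{tame} if
\begin{enumerate}
\item $P=\langle\lambda\rangle$ for an algebraic integer $\lambda>1$;
\item every other conjugate of $\lambda$ has modulus at most $\lambda^{-1/2}$, and
\item $A\subseteq a\,\Q(\lambda)$ for some $a\in\R$.
\end{enumerate}
\end{definition}

\begin{theorem}\label{thm:main}
Let $G$ be $G(I;A,P)$, the stabilizer of a finite set in $G(I;A,P)$, $T(\ell;A,P)$, or $V(\ell;A,P)$. The following are equivalent:
\begin{enumerate}
\item $G$ is a-T-menable;
\item no infinite subset of $G$ has relative property (T);
\item $(A,P)$ is tame.
\end{enumerate}
\end{theorem}

The tame slopes are easy to list (Lemma \ref{lem:list}).

\begin{corollary}\label{cor:list}
Let $\lambda>1$. The group $G([0,1];\Z[\lambda^{\pm1}],\langle\lambda\rangle)$ is a-T-menable if and only if $\lambda$ is
\begin{enumerate}
\item a rational integer;
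\item a quadratic integer whose norm $N$ satisfies $N^2<\lambda$, or
\item a cubic unit with non-real conjugates.
\end{enumerate}
\end{corollary}

Case (1) is due to Farley. Case (2) contains Cleary's golden ratio group \cite{Cleary}, and case (3) contains the tribonacci number. The line falls strictly inside the class of Pisot numbers: the slopes $1+\sqrt2$ and $3+\sqrt7$ give a-T-menable groups, while $2+\sqrt2$ and every Pisot number of degree at least four do not. Non-Pisot slopes and non-cyclic slope groups are covered by the same proof, but the Pisot case is the delicate one. By \cite{NR}, a group in Theorem \ref{thm:main} that is not a-T-menable has no proper action on a CAT(0) cubical complex. In particular, it embeds neither in $V$ nor in a diagram group.

The exponent $1/2$ comes from the central limit theorem, much as in the Kesten--Stigum bound for branching processes \cite{KS}. When $(A,P)$ is not tame, we use a sampling argument to show that a positive definite function close to $1$ cannot distinguish an element from certain translates of it. The argument has to be iterated an unbounded number of times, and our main tool is an induction principle (Theorem \ref{thm:induction}) which prevents the errors from accumulating. Its last step is the recursive colouring argument by which OpenAI proved that $F$ is not amenable \cite{OA}; see also \cite{KL}. The use of redundancy to correct errors at each stage goes back to von Neumann \cite{vN}. When $(A,P)$ is tame, we construct positive definite functions from random families of intervals.

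The paper is arranged as follows. Section \ref{sec:prelim} sets up the language of measurements, and Section \ref{sec:example} explains the threshold in an example. Section \ref{sec:arith} contains the arithmetic. The induction principle is proved in Section \ref{sec:induction} and applied in Section \ref{sec:T}, which proves (2)$\Rightarrow$(3). Section \ref{sec:haagerup} proves (3)$\Rightarrow$(1). Section \ref{sec:further} returns to diagram groups and records what remains open.

\section{States and measurements}\label{sec:prelim}

\begin{definition} \cite{CCJJV,Co1} (a-T-menability; relative property (T))
A discrete group $G$ is \emph{a-T-menable}, or has the \emph{Haagerup property}, if the constant function $1$ is a pointwise limit of normalized positive definite functions that vanish at infinity. A subset $Y\subseteq G$ has \emph{relative property (T)} if every net of normalized positive definite functions converging pointwise to $1$ converges uniformly on $Y$.
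\end{definition}

The implication (1)$\Rightarrow$(2) in Theorem \ref{thm:main} is immediate. A subset with relative property (T) retains it in any larger group. Among countable groups, a-T-menability passes to subgroups, to directed unions, and to extensions with amenable quotient \cite[Chapter 6]{CCJJV}.

\subsection{Charts}

\begin{convention}\label{conv}
Here and in Sections \ref{sec:induction} and \ref{sec:T}, $A$ and $P$ are countable, $0<\ell\in A$, and $\Gamma=G([0,\ell];A,P)$. We extend members of $\Gamma$ by the identity. Let $\Alg$ be the full group $C^*$-algebra of $\Gamma$. Let $A_0$ be the submodule generated by the elements $(p-1)a$, for $p\in P$ and $a\in A$. It is dense in $\R$.
\end{convention}

The states of $\Alg$ are the normalized positive definite functions on $\Gamma$, with the topology of pointwise convergence. The constant function is denoted by $\one$. The sets $\{\omega\mid\omega(\Delta)<1\}$, where $\Delta$ is a finite positive combination of elements $|1-g|^2$ with $g\in\Gamma$, form a basis of neighbourhoods of $\one$.

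\begin{definition} (Charts and windows)
A \emph{chart} is a map $\alpha(t)=pt+c$ with $p\in P$, $c\in A_0$ and $\alpha([0,\ell])\subseteq(0,\ell)$. The interval $\alpha([0,\ell])$ is the \emph{window} $\alpha$. We write $\alpha<\beta$ if $\alpha(\ell)<\beta(0)$.
\end{definition}

Composites of charts are charts, and every open subinterval of $(0,\ell)$ contains a window. The endomorphism $g\mapsto\alpha g\alpha^{-1}$ of $\Gamma$ induces a unital $*$-endomorphism $x\mapsto\alpha(x)$ of $\Alg$. If $\alpha<\beta$, then $\alpha(\Alg)$ and $\beta(\Alg)$ commute.

\begin{definition} (Measurements and experiments)
An \emph{effect} is an element $x\in\Alg$ with $0\le x\le1$. A \emph{measurement} is a finite family $\mathsf M=(\mathsf M(u))_u$ of effects with sum $1$; the indices $u$ are its \emph{outcomes}. To \emph{measure} an effect $x$ is to perform $(x,1-x)$, with outcomes $1$ and $0$.

An \emph{experiment} in disjoint windows $\alpha_1,\dots,\alpha_r$ performs a measurement $\mathsf M_i$ in each window $\alpha_i$, where $\mathsf M_i$ may depend on the outcomes $u_1,\dots,u_{i-1}$. In a state $\omega$, the outcome $(u_1,\dots,u_r)$ has probability
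\[ \omega\bigl(\alpha_1(\mathsf M_1(u_1))\cdots\alpha_r(\mathsf M_r(u_r))\bigr). \]
\end{definition}

The products in this formula are positive and sum to $1$. Thus an experiment, or any function of its outcome, is again a measurement.

\begin{lemma}\label{lem:move} (Moving the windows)
Fix charts $\alpha_1<\dots<\alpha_r$ and $\beta_1<\dots<\beta_r$. Perform an experiment in the windows $\alpha_i$, or the same experiment in the windows $\beta_i$. The total variation distance between the two laws tends to $0$ as $\omega\to\one$, uniformly over all experiments.
\end{lemma}

\begin{proof}
Two compact intervals with endpoints in $A$ are related by a piecewise linear homeomorphism with slopes in $P$ and breakpoints in $A$ whenever their lengths agree modulo $A_0$ \cite[Theorem A4.1]{BS}. Every chart satisfies $\alpha(0)\in A_0$ and $\alpha(\ell)\in\ell+A_0$, so this applies to the gaps between the windows. Hence some $g\in\Gamma$ has $g\alpha_i=\beta_i$ on $[0,\ell]$ for all $i$. If $e$ is the effect of an event in the first experiment, then $geg^{-1}$ is its effect in the second. Finally, $|\omega(geg^{-1})-\omega(e)|\le2\,\omega(|1-g|^2)^{1/2}$.
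\end{proof}

\subsection{Conditional independence}

A random sequence in a standard Borel space is \emph{spreadable} if all of its subsequences have the same law. By Ryll-Nardzewski's theorem, such a sequence is conditionally i.i.d.\ \cite[Theorem 1.1]{Ka}. In particular, suppose that $Y_j\in\{0,1\}$ and that the sequence of pairs $(Z,Y_j)$ is spreadable. Then the limiting frequency $W$ of ones exists almost surely, and given $(Z,W)$ the $Y_j$ are independent with mean $W$.

\begin{lemma}\label{lem:definetti} (Conditional independence in the limit)
Let $\omega_n\to\one$, and let $y_{0,n},\dots,y_{M,n}$ be effects. After passing to a subsequence, there are random variables $\hat y_0,\dots,\hat y_M\in[0,1]$ such that
\[ \omega_n\bigl(\alpha_1(y_{r_1,n})\cdots\alpha_s(y_{r_s,n})\bigr)\longrightarrow\E[\hat y_{r_1}\cdots\hat y_{r_s}] \]
for all disjoint windows $\alpha_1,\dots,\alpha_s$ and all indices $r_1,\dots,r_s$.
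\end{lemma}

\begin{proof}
Consider the measurement that chooses $r$ uniformly, measures $y_{r,n}$, and reports both $r$ and the result. Pass to a subsequence along which its joint law in $s$ windows converges for every $s$. By Lemma \ref{lem:move}, the limits are the marginals of a spreadable sequence. This sequence is conditionally i.i.d., with a random law $\pi$ whose first marginal is uniform. Put $\hat y_r=(M+1)\pi(r,1)$.
\end{proof}

\section{An example}\label{sec:example}

This section is informal, and no proof depends on it. Let $\lambda=2+\sqrt2$, write $b'$ for the conjugate of $b\in\Z[\lambda]$, and put $\theta=|\lambda'|=2-\sqrt2$. For $b$ in a bounded interval, we regard $|b'|$ as the complexity of the translation by $b$.

Suppose that a state near $\one$ distinguishes some effect from its translate by $b$. Divide this translation into $M$ equal steps. A single step is detected with advantage about $1/M$, and so it is detected reliably from about $M^2$ independent samples. An interval contains about $\lambda^j$ disjoint windows of slope $\lambda^{-j}$, so we can afford $M\approx\lambda^{j/2}$. Translating the whole interval by $b/(M\lambda^j)$ moves each window by one step, in its own coordinates. After rounding, we have detected a translation of complexity about
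\[ \frac{|b'|}{M\theta^j}\approx\frac{|b'|}{(\lambda\theta^2)^{j/2}}. \]
Since $\lambda\theta^2\approx1.17>1$, the complexity has decreased. Repetition leads to a translation of bounded complexity. Such translations are locally realized by finitely many group elements, so a state near $\one$ cannot detect them.

The difficulty is that the samples are only approximately independent, while the number of repetitions is unbounded. Section \ref{sec:induction} deals with this.

For the golden ratio we have $\lambda\theta^2<1$, and the descent fails. For the tribonacci number we have $\lambda\theta^2=1$. In that case the construction of Section \ref{sec:haagerup} succeeds because points of the plane have zero capacity.

\section{Tame pairs}\label{sec:arith}

\begin{lemma}\label{lem:list} (The tame slopes)
An algebraic integer $\lambda>1$ satisfies Definition \ref{def:tame}(2) if and only if it is in one of the three classes of Corollary \ref{cor:list}.
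\end{lemma}

\begin{proof}
Let $d$ be the degree and $N$ the norm of $\lambda$. The condition gives $1\le|N|\le\lambda^{1-(d-1)/2}$, so $d\le3$. For $d=2$ it says that $N^2\le\lambda$, and equality is impossible. For $d=3$ it forces $|N|=1$ and forces both conjugates to have modulus $\lambda^{-1/2}$. If they were real, their sum would be $0$ and $\lambda$ would be rational. Conversely, non-real conjugates of a cubic unit $\lambda$ have modulus $\lambda^{-1/2}$.
\end{proof}

\begin{definition} ($\mu$-sequences)
Let $\mu>1$ satisfy $\mu A\subseteq A$. A \emph{$\mu$-sequence} is a bounded sequence $(b_i)_{i\ge0}$ in $A$ such that $b_0=0$ and $b_{i+1}-\mu b_i$ takes only finitely many values. It is \emph{wandering} if $b_i$ takes infinitely many values.
\end{definition}

The next lemma is a variant of well-known characterizations of Pisot numbers; compare \cite{AK}.

\begin{lemma}\label{lem:pisot} (Pisot numbers)
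If there is no wandering $\mu$-sequence, then $\mu$ is an algebraic integer whose other conjugates have modulus less than $1$, and $A\subseteq a\,\Q(\mu)$ for every non-zero $a\in A$.
\end{lemma}

\begin{proof}
Rescale so that $a=1$. Given $b\in A$, put $b_1=b$ and $b_{i+1}=\mu b_i-\lfloor\mu b_i\rfloor$ for $i\geq1$. This is a $\mu$-sequence, so $b_i=b_j$ for some $1\le i<j$. Thus $(\mu^{j-1}-\mu^{i-1})b$ is an integer polynomial in $\mu$ of degree at most $j-2$. It follows that $b\in\Q(\mu)$. Taking $b=\mu$ shows that $\mu$ is an algebraic integer.

Suppose that $|\sigma\mu|\ge1$ for an embedding $\sigma$ of $\Q(\mu)$ other than the inclusion. Since $\Z[\mu]$ is a lattice in Minkowski space, every point of that space is within some constant $C$ of $\Z[\mu]$ in every coordinate. Suppose that $b_i\in\Z[\mu]$ and $|b_i|\le C$. Consider the point whose first coordinate is $-\mu b_i$, whose $\sigma$-coordinate has modulus $C+1$ and the direction of $\sigma(\mu b_i)$, and whose other coordinates vanish. (Any direction will do if $b_i=0$.) Choose $d_i\in\Z[\mu]$ within $C$ of it, and put $b_{i+1}=\mu b_i+d_i$. Then $|b_{i+1}|\le C$ and $|\sigma b_{i+1}|\ge|\sigma b_i|+1$. The $d_i$ lie in a bounded part of the lattice, so the sequence starting from $b_0=0$ is a wandering $\mu$-sequence. This is a contradiction.
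\end{proof}

\begin{proposition}\label{prop:wander} (The threshold)
If $(A,P)$ is not tame, then there are $\lambda\in P$ and an integer $M\ge1$ such that $\lambda\ge4000M^2$ and $A$ contains a wandering $M\lambda$-sequence.
\end{proposition}

\begin{proof}
Suppose not, and rescale so that $1\in A$. By Lemma \ref{lem:pisot} with $M=1$, every $\lambda\in P$ with $\lambda\ge4000$ is an algebraic integer whose other conjugates lie in the unit disc, and $P\subseteq A\subseteq\Q(\lambda)$. These numbers therefore all generate the same field, and only finitely many of them lie in $[4000,8000]$. So $P$ is not dense in $\R_{>0}$, and $P=\langle\lambda_0\rangle$ for some $\lambda_0>1$. Moreover, $\lambda_0$ is an algebraic integer, and $A\subseteq\Q(\lambda_0)=\Q(\lambda_0^j)$ for large $j$.

Let $\sigma$ be an embedding of this field other than the inclusion. Apply Lemma \ref{lem:pisot} to $M\lambda_0^j$, where $M=\lfloor(\lambda_0^j/4000)^{1/2}\rfloor$. It gives $M|\sigma\lambda_0|^j<1$. Letting $j\to\infty$, we find that $|\sigma\lambda_0|\le\lambda_0^{-1/2}$. Thus $(A,P)$ is tame.
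\end{proof}

\section{An induction principle}\label{sec:induction}

Convention \ref{conv} is in force. One should think of $z_m$ below as the event that a procedure fails at stage $m$. The hypothesis says that, apart from a small error, failure at stage $m+1$ requires two failures at stage $m$. The point is that $\eta$ and $U'$ do not depend on the number of stages.

\begin{theorem}\label{thm:induction} (Induction principle)
Let $\alpha<\beta$ be charts and let $\varepsilon>0$. There is $\eta>0$ such that, for every neighbourhood $U$ of $\one$, there is a neighbourhood $U'$ of $\one$ with the following property. If $k\ge0$ and the effects $z_0,\dots,z_k$ satisfy
\begin{equation}\label{eq:step}
\omega(z_{m+1})\le\eta+\omega\bigl(\alpha(z_m)\beta(z_m)\bigr)\qquad(0\le m<k,\ \omega\in U),
\end{equation}
then every $\omega\in U'$ with $\omega(\alpha(z_0))\le\eta$ satisfies $\omega(\alpha(z_k))\le\varepsilon$.
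\end{theorem}

\subsection{Random preorders}

A random total preorder on $\Z$ is \emph{spreadable} if its law is unchanged when it is pulled back by an increasing injection $\Z\to\Z$.

\begin{lemma}\label{lem:order} (Two low points)
Let $\preceq$ be a spreadable random total preorder on $\Z$. The probability that $0\prec j$ and $1\prec j$ for all $j\in\{-N,\dots,-1\}\cup\{2,\dots,N+1\}$ is at most $8/N^2$.
\end{lemma}

\begin{proof}
Let $w_i^+$ and $w_i^-$ be the limiting frequencies of the event $j\preceq i$ among $j>i$ and among $j<i$, respectively. Put $w_i=\max(w_i^+,w_i^-)$. Omitting finitely many indices does not change a frequency, so the law of $(w_i,w_j)$ is the same for all $i<j$.

For $1\le i\le n$, let $r_i$ count the $j\in[1,n]$ with $j\preceq i$. By conditional independence,
\[ r_i=1+(i-1)w_i^-+(n-i)w_i^++\xi_i,\qquad\E\xi_i^2\le n. \]
For any $y\geq0$, at most $y$ indices have $r_i\le y$, as one sees by considering a $\preceq$-largest one. Fix $x>0$. If $w_i\le x$ and $|\xi_i|\le xn-1$, then $r_i\le2xn$. By Chebyshev's inequality, the expected number of $i$ with $|\xi_i|>xn-1$ is bounded as $n\to\infty$. Counting pairs $i<j$ with $w_i,w_j\le x$ and letting $n\to\infty$, we obtain
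\[ \Prob(W\le x)\le4x^2,\qquad\text{where }W=\max(w_0,w_1). \]

Put $W^\pm=\max(w_0^\pm,w_1^\pm)$. For $j\ge2$, let $Y_j$ indicate that $j\preceq0$ or $j\preceq1$. This sequence has frequency $W^+$. It is spreadable jointly with the restriction of $\preceq$ to $(-\infty,1]$, which determines $W^-$. Hence
\[ \Prob(Y_2=\dots=Y_{N+1}=0,\ W^+\ge W^-)=\E[(1-W)^N;\,W^+\ge W^-]. \]
The case $W^->W^+$ is treated in the same way, using negative $j$. The probability in the lemma is therefore at most
\[ \E e^{-NW}=\int_0^\infty\Prob(W\le u/N)e^{-u}\,du\le\frac8{N^2}.\qedhere \]
\end{proof}

\subsection{Proof of the principle}

We use the theorem of Benyamini and Sternfeld \cite{BeS}: the closed unit ball of an infinite-dimensional real Hilbert space has a $\Lambda$-Lipschitz self-map $f$ such that $\|f(X)-X\|\ge\delta$ for all $X$, for some constants $\Lambda$ and $\delta>0$.

\begin{proof}[Proof of Theorem \ref{thm:induction}]
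Suppose that the theorem is false. For each $n$, the choice $\eta=1/n$ fails for some neighbourhood $U_n$, which contains a basic neighbourhood $\{\omega\mid\omega(\Delta_n)<1\}$. There are countably many charts and group elements. We can thus choose counterexamples $\omega_n,k,z_0,\dots,z_k$ such that $\omega_n\to\one$ and $\omega_n(\gamma(\Delta_n))\to0$ for every chart $\gamma$. (We suppress the dependence of $k$ and $z_m$ on $n$.)

Put $q=1/n+\Delta_n+z_0$. Lemma \ref{lem:move} shows that $\omega_n(\gamma(q))\to0$ for every chart $\gamma$. We also have the operator inequalities
\[ z_0\le q,\qquad z_{m+1}\le q+\alpha(z_m)\beta(z_m). \]
Indeed, the second holds in every state: by \eqref{eq:step} for states in $U_n$, and because $\omega(\Delta_n)\ge1$ for the others.

\smallskip
\emph{Step 1: a rank.} The function $\phi(t)=t/(1+t)$ is operator monotone on $[0,\infty)$. Define effects
\[ e_{-1}=0,\qquad e_m=\phi\bigl(q+4\alpha(e_{m-1})\beta(e_{m-1})\bigr). \]
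Since $\alpha(\Alg)$ and $\beta(\Alg)$ commute, induction gives $e_{m-1}\le e_m$. Since $z/2\le\phi(z)$ for every effect $z$, it also gives $z_m\le2e_m$. Moreover,
\begin{equation}\label{eq:rank}
e_m\le q+4\alpha(e_{m-1})\beta(e_{m-1}).
\end{equation}
Let $K$, the \emph{rank}, be the outcome of the measurement with effect $e_m-e_{m-1}$ for $K=m$ $(0\le m\le k)$ and effect $1-e_k$ for $K=\infty$.

The ranks measured in $r$ windows determine a total preorder on those windows and a subset of windows of finite rank. Pass to a subsequence along which the laws of these data converge for every $r$. By Lemma \ref{lem:move}, the limits do not depend on the windows, and they define a spreadable preorder on $\Z$. In the rest of the proof, probabilities refer to the limit as $n\to\infty$. We have $\Prob(K<\infty)\ge\varepsilon/2$.

\smallskip
\emph{Step 2: minima are rare.} Measure ranks $K_j$ in windows $\gamma_{-N}<\dots<\gamma_N$. We claim that
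\begin{equation}\label{eq:min}
\Prob\bigl(K_0<\infty\text{ and }K_0\le K_j\text{ for all }j\bigr)\le32/N^2.
\end{equation}
Let $\mathsf R(m)$ be the effect of the event $\min_{j\ne0}K_j=m$, and put $m^*=\min(m,k)$. These effects commute with $\gamma_0(\Alg)$. By \eqref{eq:rank}, the effect of the event in \eqref{eq:min} is
\[ \sum_m\mathsf R(m)\gamma_0(e_{m^*})\le\gamma_0(q)+4\sum_m\mathsf R(m)\,\gamma_0\alpha(e_{m^*-1})\,\gamma_0\beta(e_{m^*-1}). \]
The last sum is at most the effect of the event that ranks measured in $\gamma_0\alpha$ and $\gamma_0\beta$ are both smaller than every $K_j$ with $j\ne0$. Lemma \ref{lem:order} now gives \eqref{eq:min}.

\smallskip
\emph{Step 3: peaks are rare.} Let $K'$ be the minimum of the ranks in $N$ fixed disjoint subwindows. Three values $K_1',K_2',K_3'$, listed from left to right, form a \emph{valley} if $K_2'<\infty$ and $K_2'\le\min(K_1',K_3')$. They form a \emph{peak} if $\max(K_1',K_3')<\infty$ and $K_2'\ge\max(K_1',K_3')$. By \eqref{eq:min}, a valley has probability at most $32/N$. Let $\pi_N$ be the probability of a peak.

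Measure $K'$ in $r$ windows. Suppose that the consecutive triples centred at $i$ and at $j\ge i+2$ are peaks. Then $i$, $j$ and the position of the smallest value strictly between them form a valley. So, in the absence of valleys, at most two consecutive triples are peaks. Hence $(r-2)\pi_N\le2+32r^4/N$. As $r$ is arbitrary, $\pi_N\to0$ as $N\to\infty$.

\smallskip
\emph{Step 4: colouring.} This step follows \cite{OA}. Fix an integer $d\ge8\Lambda^2/\delta^2$ and charts $\gamma_-<\gamma_1<\dots<\gamma_d<\gamma_+$. For a word $w$ in $\{1,\dots,d\}$, let $\gamma_w$ be the corresponding composite. The windows $\gamma_w\gamma_\pm$ are pairwise disjoint. Measure $K'$ in all of them with $|w|\le k+3$, and let $R_w$ be the larger of the values in $\gamma_w\gamma_-$ and $\gamma_w\gamma_+$.

Call $w$ \emph{regular} if $R_w<\infty$ and $R_{wi}<R_w$ for all $i$. Define
\[ X_w=f(Y_w)\ \text{ if $w$ is regular},\qquad X_w=0\ \text{ otherwise},\qquad Y_w=\frac1d\sum_{i=1}^dX_{wi}. \]
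Ranks decrease along regular words, so this recursion determines $X_w$, for $|w|\le2$, from the $R_{wv}$ with $|v|\le k+1$. Thus the $X_w$ with $1\le|w|\le2$ are the outcomes of one and the same measurement, performed in the windows $\gamma_w$.

Let $p=\Prob(R_w<\infty)$. By Ryll-Nardzewski's theorem and Jensen's inequality, $p\ge\varepsilon^2/4$. Pass to a further subsequence. By Lemma \ref{lem:move}, the numbers $\E\|X_w\|^2$ have a common limit $s\le p$. The numbers $\E\langle X_v,X_w\rangle$, for $\gamma_v$ and $\gamma_w$ disjoint, have a common limit as well. The latter cancels when we expand $\|Y_i-Y_\emptyset\|^2$, leaving
\[ \E\|Y_i-Y_\emptyset\|^2=\frac2d\bigl(s-\E\langle X_i,Y_i\rangle\bigr)\le\frac{4p}d. \]

Let $\mathcal G$ be the event that all words of length one are regular. On $\mathcal G$ we have $Y_\emptyset=\frac1d\sum_if(Y_i)$, and so
\[ \delta^2\le\|Y_\emptyset-f(Y_\emptyset)\|^2\le\frac{\Lambda^2}d\sum_i\|Y_i-Y_\emptyset\|^2. \]
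Hence $\Prob(\mathcal G)\le4\Lambda^2p/(d\delta^2)\le p/2$.

On the other hand, if $R_w<\infty$ and $w$ is not regular, then one of $2d$ specified triples is a peak. Applying this to the empty word and then to its $d$ children gives $\Prob(\mathcal G)\ge p-2d(d+1)\pi_N$. Thus $\varepsilon^2/4\le p\le4d(d+1)\pi_N$, which is false for large $N$.
\end{proof}

\section{Relative property (T)}\label{sec:T}

Suppose that $(A,P)$ is not tame. Each group in Theorem \ref{thm:main} contains a conjugate of $G([0,\ell];A,P)$ for some $0<\ell\in A$. Choose $\lambda$, $M$ and $(b_i)$ as in Proposition \ref{prop:wander}. We replace $P$ by $\langle\lambda\rangle$, and $A$ by the submodule generated by $\ell$ and the $b_i$. Convention \ref{conv} now applies.

Multiply the sequence by $M(\lambda-1)\lambda^{-t}$, for a large integer $t$. Then $|b_i|\le\ell/10$, and
\[ c_i=b_{i+1}/M\qquad\text{and}\qquad d_i=b_i-c_i/\lambda \]
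lie in $A_0$. The $d_i$ take finitely many values, and $|d_i|\le\ell/5$.

Let $J=[\ell/3,2\ell/3]$, and let $\Alg_J$ be the $C^*$-subalgebra generated by the members of $\Gamma$ supported in $J$. For $b\in A$ with $|b|\le\ell/10$, conjugation by $\tau_b(t)=t+b$ induces a $*$-homomorphism $\tau_b\colon\Alg_J\to\Alg$.

\begin{theorem}\label{thm:uniform} (Uniform invariance under translation)
For every chart $\alpha$,
\[ \sup_{k,x}\bigl|\varphi(\alpha(x))-\varphi(\alpha(\tau_{b_k}(x)))\bigr|\longrightarrow0\qquad\text{as }\varphi\to\one, \]
where $k\ge0$ and $x$ ranges over the effects in $\Alg_J$.
\end{theorem}

This gives (2)$\Rightarrow$(3) in Theorem \ref{thm:main}. Indeed, let $y\in\Gamma$ be non-trivial and supported in $J$, and take $x=|1-y|^2/4$. The elements $\alpha(\tau_{b_k}(y))$ then form a set with relative property (T). The set is infinite because $(b_k)$ is wandering.

\subsection{Certificates}

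Put $D=\lfloor\lambda/4\rfloor$, so that $\sqrt D\ge28M$. Choose charts $\beta_1<\dots<\beta_D$ of slope $1/\lambda$ with windows in $J$. The maps $\beta_j^i=\tau_{d_i}\beta_j$ are also charts, and there are only finitely many of them. They satisfy
\begin{equation}\label{eq:carry}
\tau_{b_i}\beta_j=\beta_j^i\tau_{c_i}.
\end{equation}
For $1\le t\le D$, let $h_t(p_1,\dots,p_D)$ be the probability of at least $t$ successes in independent trials with probabilities $p_j$. This polynomial is affine in each variable. Put $H_t(p)=h_t(p,\dots,p)$.

\begin{lemma}\label{lem:binomial} (The square-root gain)
If $0\le p'\le p\le1$, then some $t$ satisfies
\[ H_t(p)-H_t(p')\ge\tfrac17\min\bigl(1,\sqrt D\,(p-p')\bigr). \]
\end{lemma}

\begin{proof}
The $H_t$ are increasing, so we may assume that $p-p'\le D^{-1/2}$. We have $H_t'(u)=D\,\Prob(S_u=t-1)$, where $S_u$ is binomial with parameters $D-1$ and $u$. For $u\in[p',p]$, Chebyshev's inequality puts $S_u$ in
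\[ [(D-1)p'-\sqrt D,\ (D-1)p+\sqrt D] \]
with probability at least $3/4$. This interval contains at most $4\sqrt D$ integers. Summing over the corresponding $t$ and integrating in $u$, we find a $t$ with $H_t(p)-H_t(p')\ge\frac3{16}\sqrt D(p-p')$.
\end{proof}

\begin{definition} (Certificates and their successors)
A \emph{certificate of level $i$} is a pair $(x,i)$, where $x\in\Alg_J$ is an effect. Given a certificate $(x,i+1)$, put
\[ y_r=\tau_{rc_i}(x)\quad(0\le r\le M),\qquad\bar y=\frac1M\sum_{r=0}^{M-1}y_r,\qquad\bar y'=\frac1M\sum_{r=1}^My_r. \]
Its \emph{successors} are the $D$ certificates $(x_t,i)$, where
\[ x_t=h_t\bigl(\beta_1(\bar y),\dots,\beta_D(\bar y)\bigr)\in\Alg_J. \]
\end{definition}

Note that $y_0=x$ and $y_M=\tau_{b_{i+1}}(x)$. By \eqref{eq:carry},
\begin{equation}\label{eq:successor}
\tau_{b_i}(x_t)=h_t\bigl(\beta_1^i(\bar y'),\dots,\beta_D^i(\bar y')\bigr).
\end{equation}

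\begin{definition} (Tests)
Fix $0<\rho\le1/28$, an integer $L\ge1$, and $2L$ disjoint windows. To \emph{test} $(x,i)$ is to measure $x$ in the first $L$ windows and $\tau_{b_i}(x)$ in the others. The \emph{score} is the frequency of ones in the first group minus the frequency in the second. The certificate \emph{passes} if its score is at least $2\rho$.
\end{definition}

A test is a measurement, so it can be performed in any window.

\begin{lemma}\label{lem:tests} (Reliability of tests)
Perform tests in fixed disjoint windows. As $\omega\to\one$, each of the following events has probability at most $1/(L\rho^2)+o(1)$, uniformly in the certificate:
\begin{enumerate}
\item a certificate of positive level passes, and none of its successors does;
\item a certificate of level $0$ passes;
\item two tests of one certificate have scores differing by at least $\rho$.
\end{enumerate}
The same is true if the certificate is selected by an arbitrary experiment in finitely many fixed windows to the left of the tests.
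\end{lemma}

\begin{proof}
It suffices to bound the limit superior along a sequence of certificates and a sequence $\omega_n\to\one$. For (1), pass to a subsequence on which $d_i$ is constant, and apply Lemma \ref{lem:definetti} to $y_0,\dots,y_M$. In the limit, conditionally on the $\hat y_r$, the tests are independent and each score has variance at most $1/(2L)$. The certificate has mean score $\hat y_0-\hat y_M$. By \eqref{eq:successor}, its $t$-th successor has mean score $H_t(p)-H_t(p')$, where
\[ p=\frac1M\sum_{r=0}^{M-1}\hat y_r,\qquad p'=\frac1M\sum_{r=1}^M\hat y_r,\qquad p-p'=\frac{\hat y_0-\hat y_M}M. \]
If $\hat y_0-\hat y_M<\rho$, the certificate passes with probability at most $1/(2L\rho^2)$. Otherwise $\sqrt D(p-p')\ge28\rho$, and Lemma \ref{lem:binomial} gives a successor with mean score at least $4\rho$. That successor fails with probability at most $1/(8L\rho^2)$. This proves (1). Parts (2) and (3) follow from Lemma \ref{lem:definetti} and Chebyshev's inequality in the same way; for (2), recall that $b_0=0$.

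For the last assertion, fix $\alpha<\beta$. By Lemma \ref{lem:move}, we may assume that the selection is a measurement $\mathsf M$ in $\alpha$ and that the tests take place in $\beta$. Given the outcome $u$, the tests are governed by the state
\[ \omega_u(x)=\frac{\omega\bigl(\alpha(\mathsf M(u))\beta(x)\bigr)}{\omega\bigl(\alpha(\mathsf M(u))\bigr)}. \]
The average of $\omega_u$ over $u$ is $\omega\circ\beta$, which tends to $\one$. By Markov's inequality, $\omega_u$ lies in any given basic neighbourhood of $\one$ with probability $1-o(1)$, uniformly in $\mathsf M$. We can therefore apply the first assertion to $\omega_u$.
\end{proof}

\subsection{The search}

\begin{proof}[Proof of Theorem \ref{thm:uniform}]
By Lemma \ref{lem:move}, it suffices to treat one chart $\alpha$. Fix $\alpha<\beta<\gamma$. Suppose that the theorem fails. Replacing $x$ by $1-x$ if necessary, we find $0<\rho\le1/28$ and states $\varphi$ arbitrarily close to $\one$ such that
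\begin{equation}\label{eq:gap}
\varphi(\alpha(x))-\varphi(\alpha(\tau_{b_k}(x)))\ge5\rho
\end{equation}
for some certificate $(x,k)$ depending on $\varphi$. Necessarily $k\ge1$. Let $\eta\le1/4$ be given by Theorem \ref{thm:induction} for $\varepsilon=1/2$, and choose $L$ so that $4D/(L\rho^3)\le\eta$.

For $0\le m\le k$, we define a measurement $\mathsf S_m$ that either \emph{fails} or outputs a certificate of level $k-m$. The measurement $\mathsf S_0$ tests $(x,k)$, and outputs it if it passes. The measurement $\mathsf S_{m+1}$ first performs $\mathsf S_m$ in $\alpha$ and in $\beta$, and fails if both fail. Otherwise it takes the leftmost certificate obtained and tests its successors in $D$ fixed disjoint subwindows of $\gamma$. It outputs the first successor that passes, and fails if there is none. Let $z_m$ be the effect of the failure of $\mathsf S_m$.

Suppose that $\mathsf S_{m+1}$ fails, but not because both copies of $\mathsf S_m$ fail. Then one of at most $2D$ certificates tested in the last round of these two copies has passed, and none of its successors passes in $\gamma$. Each of these certificates is either $(x,k)$ or is selected in fixed windows to the left of its test. By Lemma \ref{lem:tests}(1),
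\[ \omega(z_{m+1})\le\omega\bigl(\alpha(z_m)\beta(z_m)\bigr)+\frac{2D}{L\rho^2}+o(1). \]
Thus \eqref{eq:step} holds on a neighbourhood $U$ of $\one$ that does not depend on $x$, $k$ or $m$. Let $U'$ be given by Theorem \ref{thm:induction}. By Lemma \ref{lem:tests}(2), we may shrink $U'$ so that
\begin{equation}\label{eq:end}
\omega(\alpha(z_k))>1/2\qquad\text{for all }\omega\in U',
\end{equation}
again independently of $x$ and $k$.

It remains to find $\omega\in U'$ with $\omega(\alpha(z_0))\le\eta$. Let $v$ be the effect of the event that a test of $(x,k)$ has score at least $3\rho$. For $\varphi$ near $\one$, \eqref{eq:gap} and Lemma \ref{lem:move} show that the test in the window $\alpha$ has mean score at least $4\rho$. Scores are at most $1$, so $\varphi(\alpha(v))\ge\rho$. Define a state by
\[ \omega(z)=\frac{\varphi(\alpha(v)\beta(z))}{\varphi(\alpha(v))}. \]
Since $\omega\le\rho^{-1}\varphi\circ\beta$, we have $\omega\in U'$ when $\varphi$ is close enough to $\one$. By Lemma \ref{lem:tests}(3), we then also have
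\[ \omega(\alpha(z_0))\le\frac1{L\rho^3}+o(1)\le\eta. \]
Theorem \ref{thm:induction} gives $\omega(\alpha(z_k))\le1/2$, contradicting \eqref{eq:end}.
\end{proof}

\section{a-T-menability for tame pairs}\label{sec:haagerup}

Let $(A,P)$ be tame, with $P=\langle\lambda\rangle$. The groups in Theorem \ref{thm:main} are then countable. The members of $G(I;A,P)$ that are the identity near both ends of $I$ form a normal subgroup with solvable quotient. A finitely generated subgroup of this normal subgroup, or of $V(\ell;A,P)$, is conjugate by an affine map into
\[ V_m=V(m;\Z[\lambda^{\pm1}],\langle\lambda\rangle) \]
for some integer $m\ge1$, as one sees by clearing denominators. Also $T(\ell;A,P)\le V(\ell;A,P)$. The following theorem therefore completes the proof of Theorem \ref{thm:main}.

\begin{theorem}\label{thm:positive}
If $\lambda$ is in one of the classes of Corollary \ref{cor:list}, then $V_m$ is a-T-menable.
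\end{theorem}

If $\lambda\in\Z$, then $V_m$ is a Higman--Thompson group. It embeds in Thompson's group $V$, and the theorem is due to Farley \cite{Fa2}. We assume from now on that $\lambda$ is quadratic or cubic. In place of Farley's standard intervals, we use weighted intervals whose endpoints lie in a cut-and-project set \cite{Meyer}. We select them at random, as in Mandelbrot's random cutouts \cite{Mandelbrot}.

We extend each $g\in V_m$ by the identity, and call a point \emph{singular} for $g$ if $g$ is not affine on any neighbourhood of it.

\subsection{Weighted blocks}

Let $\Ord=\Z[\lambda]$. Let $x\mapsto x'$ be an embedding of $\Q(\lambda)$ other than the inclusion, and put $\theta=|\lambda'|$. In the quadratic case $\lambda\theta^2<1$, and in the cubic case $\lambda\theta^2=1$. Norms of non-zero elements of $\Ord$ are non-zero integers. Hence distinct $x,y\in\Ord$ with $|x'|,|y'|\le t$ satisfy
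\begin{equation}\label{eq:separate}
|x-y|\ge(2t)^{-1}\ \text{ (quadratic case)},\qquad|x-y|\ge(2t)^{-2}\ \text{ (cubic case)}.
\end{equation}
Call $a\in\R$ \emph{$l$-special} if $\lambda^la\in\Ord$ and $|(\lambda^la)'|\le1/8$. Distinct $0$-special points are at least $4$ apart.

The set $\{(x,x')\mid x\in\Ord\}$ is a lattice in $\R^2$ or $\R\times\mathbb C$, and its first projection is dense. So there is $R_0\ge2$ such that every interval of length $1/3$ contains some $u\in\Ord$ with $|u'|\le R_0$.

Given $R>2R_0$ and $0<r<1/16$, define
\[ \chi(z)=\left[\frac{\log(R/|z|)}{\log(R/R_0)}\right],\qquad\psi(z)=\left[\frac{\log(|z|/r)}{\log(1/(8r))}\right], \]
where the brackets denote truncation to $[0,1]$, and $\chi(0)=1$, $\psi(0)=0$. For $u\in\Ord$, put
\[ w(u)=\chi(u')\cdot\min\{\psi(x')\mid x\in\Ord,\ u<x<u+1\}. \]

\begin{definition} (Blocks and weights)
Let $Z$ be the countable set of right-continuous piecewise affine injections $[0,1)\to[-2,m+2)$ with slopes in $\langle\lambda\rangle$ and all other data in $\Z[\lambda^{\pm1}]$. The group $V_m$ acts on $Z$ by composition. A \emph{block of level $k\ge0$} is a member of $Z$ of the form
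\[ f_{k,u}(t)=\lambda^{-k}(u+t),\qquad u\in\Ord. \]
Its \emph{weight} is $W(f_{k,u})=w(u)$. All other members of $Z$ have weight $0$.
\end{definition}

We speak of members of $Z$ as containing points, or one another, when their images do. By \eqref{eq:separate}, each level has finitely many blocks of non-zero weight.

\begin{lemma}\label{lem:cover} (Covering)
Let $l\ge0$. Suppose that an interval $[s,t)$ meets $[0,m]$, has length at most $\lambda^{-l}/3$, and has no $l$-special point in its interior. Then it lies in a block of level $l$ and weight $1$.
\end{lemma}

\begin{proof}
Any interval of length $\lambda^{-l}$ that meets $[0,m]$ lies in $[-2,m+2)$. After rescaling, it therefore suffices to take $l=0$ and find $u$ with $w(u)=1$ and $[s,t)\subseteq[u,u+1)$. If there is a $0$-special point $a$ in $[s-2/3,s]$, take $u=a$. If there is one in $[t,t+2/3]$, take $u=a-1$. Otherwise, take $u\in[s-2/3,s-1/3]$ with $|u'|\le R_0$. In each case $\chi(u')=1$, and $(u,u+1)$ has no $0$-special point.
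\end{proof}

\begin{lemma}\label{lem:energy} (The change of weights)
Let $g\in V_m$, and let $Z_g=\{f\in Z\mid W(f)\ne W(gf)\}$. There is $k_0$, depending on $g$, $R$ and $r$, with the following properties.
\begin{enumerate}
\item Apart from finitely many exceptions, every $f\in Z_g$ is a block, and if its level is $k$, then it is strictly contained in a block of weight $1$ at each level $l$ with $0\le l\le k-k_0$.
\item Let $\mathcal E_k$ be the sum of $(W(f)-W(gf))^2$ over the blocks $f$ of level $k$. Then $\mathcal E_k$ is finite, and
\[ \limsup_{k\to\infty}\mathcal E_k\le C_g\left(\frac1{\log(R/R_0)}+\frac{R^2}{\log(1/(8r))}\right), \]
where $C_g$ does not depend on $R$ or $r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $a$ be singular for $g$ or $g^{-1}$. For large $k$ we have $\lambda^ka\in\Ord$ and $|(\lambda^ka)'|\le r$. So $a$ is interior to only finitely many blocks of non-zero weight. It follows that, with finitely many exceptions, $f\in Z_g$ is a block $f_{k,u}$ of large level on which $g$ is one of its affine pieces $t\mapsto\lambda^jt+c$. Then
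\[ gf=f_{k-j,u+h},\qquad h=\lambda^{k-j}c\in\Ord,\qquad|h'|\le C\theta^k. \]
Here and below, $C$ denotes constants independent of $R$, $r$ and $k$. We may assume that $|h'|\le r/2$.

Choose $k_0$ with $\theta^{k_0}\le r$ and $\lambda^{k_0}\ge3$. Suppose that $l\le k-k_0$ and that an $l$-special point $a$ is interior to $f$. Then $x=\lambda^ka$ lies in $\Ord\cap(u,u+1)$, and $|x'|\le r/2$. This gives $w(u)=w(u+h)=0$, contrary to $f\in Z_g$. Also $f$ meets $[0,m]$, since $gf\ne f$. Lemma \ref{lem:cover} now proves (1).

For (2), only finitely many $u$ at each level contribute, and for large $k$ they satisfy $|u'|\le2R$ and lie in an interval of length $(m+4)\lambda^k$. In the quadratic case there are $O(\lambda^k)$ of them, by \eqref{eq:separate}. Since $\chi$ and $\psi$ are Lipschitz, $\mathcal E_k=O(\lambda^k\theta^{2k})\to0$.

In the cubic case, \eqref{eq:separate} shows that an interval of length $T$ contains at most $1+4Tt^2$ points $x\in\Ord$ with $|x'|\le t$. We have
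\[ |w(u+h)-w(u)|\le|h'|\Bigl(\chi_1(u')+\max_{x\in\Ord\cap(u,u+1)}\psi_1(x')\Bigr), \]
where
\begin{align*}
\chi_1(z)&=\frac2{|z|\log(R/R_0)}&&\text{for }R_0/2\le|z|\le2R,\\
\psi_1(z)&=\frac2{|z|\log(1/(8r))}&&\text{for }r/2\le|z|\le1/4,
\end{align*}
and both functions vanish elsewhere. Divide the two annuli into dyadic annuli. For large $k$, the counting bound gives
\[ \sum_u\chi_1(u')^2\le\frac{C\lambda^k}{\log(R/R_0)},\qquad\sum_x\psi_1(x')^2\le\frac{C\lambda^k}{\log(1/(8r))}, \]
where $u$ and $x$ range over the points of $\Ord$ in the interval of length $(m+4)\lambda^k$. Each $x$ lies in $(u,u+1)$ for at most $CR^2$ values of $u$ with $|u'|\le2R$. Since $|h'|^2\le C\lambda^{-k}$, this proves (2).
\end{proof}

\subsection{The positive definite functions}

\begin{proof}[Proof of Theorem \ref{thm:positive}]
Let $0<\varepsilon\le1/2$. Select each $f\in Z$ independently with probability $p_f=\varepsilon W(f)^2$. Call $f$ \emph{covered} if it is strictly contained in a selected element. Let $\Omega$ be the set of selected elements that are not covered, and let $\nu$ be the law of $\Omega$. Every selected element lies in a member of $\Omega$. Define
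\[ \varphi(g)=\int\sqrt{d\nu\;d(g\nu)}. \]
This is a matrix coefficient of the Koopman representation of any quasi-invariant measure dominating $\nu$. So $\varphi$ is a normalized positive definite function, and $\varphi(g)=\varphi(g^{-1})$.

We first show that $\varphi$ vanishes at infinity. Given $n$, let $\Sigma$ be the finite set of points of $[0,m]$ that are $l$-special for some $0\le l<n$. Suppose that $g$ has a singular point $a\notin\Sigma$. By Lemma \ref{lem:cover}, $a$ is interior to a block of weight $1$ at each of the first $n$ levels. Thus, with probability at least $1-(1-\varepsilon)^n$, it is interior to a member of $\Omega$. In that event $g\Omega$ contains a map that is not affine, and such configurations have $\nu$-measure zero. Hence $\varphi(g)\le(1-\varepsilon)^{n/2}$.

Consequently, if $\varphi(g)>(1-\varepsilon)^{n/2}$, then all singular points of $g$ and $g^{-1}$ lie in $\Sigma$. There are finitely many such $g$, since $g$ is determined by the way it matches its maximal affine pieces with those of $g^{-1}$.

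It remains to make $\varphi$ close to $1$ on a given finite set. Fix $g$. The measure $\nu'=g^{-1}\nu$ results from the same construction with the probabilities $p_f'=p_{gf}$. Let $\bar\nu$ result from $\bar p_f=(p_f+p_f')/2$. List the $f$ with $\bar p_f>0$ so that the measures of their images do not increase; only finitely many exceed any positive bound. Whether $f$ is covered is determined by the earlier members of $\Omega$. Given these, $f$ belongs to $\Omega$ with probability $p_f$ if it is not covered, and with probability $0$ if it is. The same holds for $\bar\nu$ with $\bar p_f$.

The relative entropy of the Bernoulli law $p_f$ with respect to $\bar p_f$ is at most
\[ \frac{(p_f-\bar p_f)^2}{\bar p_f(1-\bar p_f)}\le2\varepsilon\bigl(W(f)-W(gf)\bigr)^2. \]
The chain rule for relative entropy therefore gives
\[ H(\nu\mid\bar\nu)\le2\varepsilon\sum_{f\in Z_g}\bigl(W(f)-W(gf)\bigr)^2\,\Prob(f\text{ is not covered}). \]
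By Lemma \ref{lem:energy}(1), the right side is at most
\[ O(\varepsilon)+2\varepsilon\sum_{k\ge k_0}\mathcal E_k(1-\varepsilon)^{k-k_0}. \]
Hence $\limsup_{\varepsilon\to0}H(\nu\mid\bar\nu)\le2\limsup_k\mathcal E_k$. Moreover, $H(\nu'\mid\bar\nu)=H(\nu\mid g\bar\nu)$ is the quantity just estimated, with $g^{-1}$ in place of $g$.

Choose $R$ large, then $r$ small, and then $\varepsilon$ small. By Lemma \ref{lem:energy}(2), both entropies become as small as we like, simultaneously for all $g$ in a finite set. By Pinsker's inequality, so does the total variation distance between $\nu$ and $\nu'$. This distance is an upper bound for $1-\varphi(g)$.
\end{proof}

\section{Diagram groups and further directions}\label{sec:further}

\subsection{Diagram groups}

The groups with irrational slopes in Corollary \ref{cor:list} do not owe their a-T-menability to an embedding in a diagram group. This follows by combining known results. Guba and Sapir \cite{GS} embed every countable diagram group in an extension of a right-angled Artin group by $F$. Right-angled Artin groups are residually nilpotent, so a countable non-abelian simple subgroup of a diagram group embeds in $F$.

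The compactly supported members of $G(I;A,P)$ have a simple commutator subgroup \cite{BS}. If $\lambda$ is irrational, this subgroup contains two elements that act on a common interval as translations by small, rationally independent amounts. Such a pair is an $F$-obstruction in the sense of Hyde and Moore, and a group containing one does not embed in $F$ \cite{HM}.

With Theorem \ref{thm:main}, we conclude that $G(I;A,P)$ can embed in a diagram group only if $P=\langle n\rangle$ for an integer $n$ and $A\subseteq a\Q$. Up to rescaling and directed unions, these are the pairs treated in \cite{Fa3}.

\subsection{Cubical complexes}

Theorem \ref{thm:main} decides the existence of a proper action on a CAT(0) cubical complex in the negative for every pair that is not tame. Our methods leave the irrational tame pairs open.

\begin{problem}
Let $\lambda$ be in class (2) or (3) of Corollary \ref{cor:list}. Does $G([0,1];\Z[\lambda^{\pm1}],\langle\lambda\rangle)$ act properly on a CAT(0) cubical complex?
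\end{problem}

\end{document}
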